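\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Tt}{\mathcal T}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cst}{\underline{1}}
\newcommand{\bs}{\backslash}
\newcommand{\hG}{\widehat G}
\newcommand{\hB}{\widehat B}
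\newcommand{\hT}{\widehat T}
\newcommand{\hU}{\widehat U}
\newcommand{\hP}{\widehat P}
\newcommand{\hL}{\widehat L}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\mon}{\mathrm{mon}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\SBim}{SBim}
\DeclareMathOperator{\DK}{DK}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Universal parabolic/Whittaker duality]{Universal parabolic/Whittaker Koszul duality for arbitrary Kac--Moody root data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify $K$-motives on the parabolic Hecke stacks of a Kac--Moody group with bi-Whittaker monodromic sheaves on the Langlands dual group. The equivalence holds over the integers, for every root datum and every pair of finitary parabolic subgroups, and it respects convolution. For Borel subgroups, this removes both hypotheses on the root datum from the universal Koszul duality of Eberhardt and Eteve. For general parabolic subgroups, it gives the extension they predicted.

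The proof rests on an axiomatic characterization of the Hecke categories involved. We also construct a geometric Whittaker model for Betti sheaves with arbitrary monodromy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Koszul duality, in the form developed by Beilinson--Ginzburg--Soergel \cite{BGS} and Bezrukavnikov--Yun \cite{BY}, relates equivariant sheaves on the flag variety of a Kac--Moody group $G$ to unipotently monodromic sheaves for the dual group $\hG$. Building on the finite-dimensional case \cite{Eb1,Tay}, Eberhardt and Eteve \cite{EE1} removed the condition of unipotence. Their \emph{universal Koszul duality} is a monoidal equivalence
\[
\Hh^K_\Dd\simeq\Hh^{\mon}_{\hD}
\]
between a category of $K$-motives on $B\bs G/B$ and a category of monodromic sheaves on $\hU\bs\hG/\hU$. The theorem is subject to three restrictions.
\begin{enumerate}
\item The root datum $\Dd$ must be \emph{free}: the simple roots are linearly independent. This excludes loop groups, on either side, unless one enlarges them.
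\item It must be \emph{of simply-connected type}: every simple coroot is indivisible. This excludes $G=\mathrm{PGL}_2$ and $G=\mathrm{SO}_{2n+1}$.
\item Only Borel subgroups occur. A duality between $K$-motives on parabolic double quotients and bi-Whittaker sheaves is predicted in \cite[\S1.8.1]{EE1} and again in \cite[\S1.6]{EE2}. Defining the Whittaker side is part of that problem.
\end{enumerate}
In this article we lift all three. We use the sheaf formalisms of \cite{EE1,EE2}, but not their main theorems.

\subsection{Recognizing Hecke categories}
Let $X$ be the character lattice of the maximal torus of $G$ and let $R=\Z[X]$. Restrictions (1) and (2) enter through the bimodules $R\otimes_{R^s}R$, which give the wrong category in general, see Remark~\ref{rem:compare}. We use instead
\[
B_s=\{(f,g)\in R_e\oplus R_s\mid f\equiv g \bmod (1-e^{\alpha_s})\}.
\]
Following an idea of Abe \cite{Abe}, we also remember a grading of the generic fiber by the Weyl group. This gives a monoidal category $\SBim_\Dd$.

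We then isolate three axioms for a stable monoidal category, see Definition~\ref{def:hecke}. They ask for standard objects, a relation in rank one, and a module category of rank one.

\begin{theorem*}[Theorem~\ref{thm:recognition}]
Every category satisfying these axioms is monoidally equivalent to $\Ch^b(\SBim_\Dd)$.
\end{theorem*}

The module category provides the analog of Soergel's functor \cite{So}. Whittaker modules serve this purpose in \cite{BY,DLYZ}, and a closely related monoidal functor is defined by vanishing cycles in \cite{IY,LNY,Tay}. Our second abstract result, Theorem~\ref{thm:parabolic}, says that the same module category determines all parabolic versions of the Hecke category, together with their convolution.

\subsection{Parabolic $K$-theoretic Hecke categories}
For standard parabolic subgroups $P_I,P_J\subset G$ of finite type, we let
\[
\Hh^K_{I,J}\subset\DK(P_I\bs G/P_J)
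\]
consist of the reduced $K$-motives whose pullback to $B\bs G/B$ lies in $\Hh^K_\Dd$. If the Levi factor of $P_I$ has simply-connected derived group, this is the category studied in \cite{EE2}. That paper describes it by singular Soergel bimodules, assuming that $\Dd$ and $\pi_1(G)$ are free.

\subsection{Whittaker categories}
There is no Artin--Schreier sheaf in the analytic topology. Substitutes are used on the affine Grassmannian in \cite{Sa,CHS}. As Dhillon and Taylor explain in \cite{DT1}, the usual Kirillov model conflicts with arbitrary monodromy. They therefore define the Iwahori--Whittaker categories of a loop group algebraically, by induction from the finite Hecke category.

We work geometrically, with sheaves depending on an additional real variable. This device is due to Tamarkin \cite{Tam} and underlies enhanced sheaves \cite{DK} and wild Betti sheaves \cite{Sch}. In this setting we can impose Whittaker conditions of type $I$ on the left and of type $J$ on the right. The torus does not preserve such conditions, so monodromicity is expressed through averaging: $\Hh^{\mon}_{I,J}$ is the thick subcategory generated by the Whittaker averages of objects of $\Hh^{\mon}_{\hD}$.

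\subsection{Universal Koszul duality}
Both sides satisfy our axioms, which gives the main result.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $\Dd$ be any Kac--Moody root datum. There are monoidal equivalences
\[
\Hh^K_\Dd\simeq\Ch^b(\SBim_\Dd)\simeq\Hh^{\mon}_{\hD}.
\]
Their composite extends to equivalences
\[
\Hh^K_{I,J}\simeq\Hh^{\mon}_{I,J}
\]
for all finitary $I$ and $J$, coherently compatible with convolution.
\end{theorem*}

For $J=\emptyset$ we obtain a universal form of the parabolic/Whittaker duality of \cite{BY}, see Corollary~\ref{cor:onesided}. Since loop groups are now allowed, the theorem can also be composed with the tame local Betti Langlands equivalence of \cite{DT2}. This realizes coherent sheaves on the Steinberg stack of an adjoint group as $K$-motives on an affine flag variety, see Corollary~\ref{cor:loop}.

\subsection{Further directions}
We treat connected groups only. We also do not compare our Whittaker categories with the induced ones of \cite{DT1}. Such a comparison should lead to a $K$-theoretic Satake equivalence at $q=1$.

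\subsection{Structure}
Section~\ref{sec:km} introduces the groups and the category $\SBim_\Dd$. The two abstract theorems are proved in Section~\ref{sec:axioms}, and their hypotheses are checked for $K$-motives in Section~\ref{sec:K}. Section~\ref{sec:whit} sets up Whittaker sheaves, for which the hypotheses are checked in Section~\ref{sec:mon}. The duality is deduced in Section~\ref{sec:main}.

\subsection{Notations}
Stable categories are $\infty$-categories, and products and actions on them are exact in each variable. We write $\Map$ for mapping spectra and $\Hom=\pi_0\Map$. Thick subcategories are stable and closed under summands. For an additive category $\Tt$, we write $\Ch^b(\Tt)$ for the stable category of bounded complexes up to homotopy equivalence. We often abbreviate a convolution $M*N$ to $MN$.

\section{Kac--Moody groups and Soergel bimodules}\label{sec:km}

\subsection{Root data and groups}
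Fix a Kac--Moody root datum $\Dd=(X,\{\alpha_s\}_{s\in S},\{\alpha^\vee_s\}_{s\in S})$. Thus $S$ is finite, $X$ is a lattice, and the pairings of the $\alpha_s\in X$ with the $\alpha_t^\vee\in X^\vee$ form a generalized Cartan matrix. Nothing else is assumed. Let $(W,S)$ be the Coxeter system of this matrix. Its action on $X$ need not be faithful.

Let $G\supset B\supset T$ be the groups attached to $\Dd$ over an algebraically closed field of characteristic zero, see \cite{Ku,Ro} and \cite[\S2]{EE1}. Let $\hG\supset\hB=\hT\ltimes\hU$ be the complex groups attached to the dual datum $\hD$. Then $X=X^*(T)=\pi_1(\hT)$, and the $\alpha_s\colon\C^\times\to\hT$ are the simple coroots of $\hG$.

The letters $I,J,J'$ always denote \emph{finitary} subsets of $S$, so that $W_I$ is finite, with longest element $w_I$. The corresponding parabolic subgroups are $P_I$, with Levi factor $L_I$, and $\hP_I=\hL_I\ltimes\hU^I$. We write $\hU_I,\hU_I^-\subset\hL_I$ for the positive and negative maximal unipotent subgroups.

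\subsection{The big cell}\label{sec:bigcell}
The space $Y=\hG/\hU$ is the union of the cells $Y_w=\hB w\hB/\hU\cong\C^{\ell(w)}\times\hT$. The union $Y_{\le d}$ of the cells with $\ell(w)\le d$ is a complex variety, which we give the analytic topology.

For $s\in S$, let $x_s(z)$, $y_s(z)$ and $\dot s$ be the images of
$\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$
under the root homomorphism $\mathrm{SL}_2\to\hG$. A computation in $\mathrm{SL}_2$ gives
\begin{equation}\label{eq:sl2}
x_s(z)\dot s^{-1}t\,\hU=y_s(z^{-1})\alpha_s(z)t\,\hU\qquad(z\in\C^\times,\ t\in\hT).
\end{equation}

Let $\hU^-$ be the group generated by the negative real root subgroups. Let $\chi\colon\hU^-\to\C$ be the sum of the projections to the negative simple root subgroups, so $\chi(y_s(z))=z$. The big cell $\Omega=\hU^-\hT\hU/\hU\cong\hU^-\times\hT$ is open in $Y$. We regard $\chi$ and the projection $\tau$ to $\hT$ as functions on $\Omega$. They are regular on each $\Omega\cap Y_{\le d}$.

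The map $\tau\colon\Omega\cap Y_{\le d}\to\hT$ is a trivial bundle with contractible fiber. Indeed, the fiber is the intersection of the big cell of $\hG/\hB$ with a union of Schubert varieties. The $\C^\times$-action given by the principal grading contracts it to the base point.

\subsection{Soergel bimodules}
Let $R=\Z[X]$ and let $Q$ be its fraction field. An object of the category $\Aa$ is an $R$-bimodule $M$, finitely generated and projective as a right module, with a decomposition into sub-bimodules
\[
M\otimes_RQ=\bigoplus_{w\in W}M^w,\qquad vr=w(r)v\quad\text{for }v\in M^w,\ r\in R.
\]
Morphisms are bimodule maps preserving the decompositions. The category $\Aa$ is idempotent complete. It is monoidal under $\otimes_R$, with $(M\otimes_RN)^w=\bigoplus_{xy=w}M^x\otimes_QN^y$.

Let $R_w\in\Aa$ be $R$ with right action twisted by $w$, placed in degree $w$. Since $s(r)\equiv r$ modulo $1-e^{\alpha_s}$, the subset $B_s\subset R_e\oplus R_s$ of the introduction is a sub-bimodule. It is an extension of $R_s$ by $R_e$, hence an object of $\Aa$.

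\begin{definition}
The category $\SBim_\Dd\subset\Aa$ consists of the summands of finite direct sums of objects $B_{s_1}\otimes_R\dots\otimes_RB_{s_k}$, where $k\geq0$.
\end{definition}

\begin{remark}\label{rem:compare}
If $\Dd$ is of simply-connected type, then $B_s=R\otimes_{R^s}R$ by \cite[\S2.5]{EE1}. If $\Dd$ is free, then $W$ acts faithfully on $X$ and all bimodule maps preserve the decompositions. Under both hypotheses we thus recover the category of \cite{EE1}. For $\mathrm{PGL}_2$, in contrast, $R\otimes_{R^s}R$ is given by a congruence modulo $1-e^{2\alpha_s}$. For a loop group, all translations in $W$ act trivially on $X$.
\end{remark}

\begin{lemma}\label{lem:Bs}
Let $0\to R_e\xrightarrow{i}N\xrightarrow{q}R_s\to0$ be a sequence in $\Aa$ which is exact on bimodules. Suppose that there is a surjective morphism $p\colon N\to R_e$ with $pi=1-e^{\alpha_s}$. Then $N\cong B_s$.
\end{lemma}
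\begin{proof}
Choose $v\in N$ with $q(v)=1$. Then $i(1),v$ is a basis of $N$ as a left module. The morphism $(p,q)\colon N\to R_e\oplus R_s$ sends it to $(1-e^{\alpha_s},0)$, $(p(v),1)$ and is therefore injective. As $p$ is surjective, $p(v)$ is a unit in $R/(1-e^{\alpha_s})=\Z[X/\Z\alpha_s]$.

Because $\langle\alpha_s,\alpha_s^\vee\rangle=2$, the group $X/\Z\alpha_s$ is isomorphic to $\Z^k$ or $\Z^k\times\Z/2$. In both cases the units of its group ring are the group elements, up to sign. To see this in the second case, identify the ring with the pairs of Laurent polynomials which agree modulo $2$. So $p(v)$ is congruent to a unit $u$ of $R$, and the image of $(p,uq)$ is $B_s$.
\end{proof}

\section{Recognizing Hecke categories}\label{sec:axioms}

\subsection{The axioms}
In a monoidal category, the endomorphisms of the unit $\one$ act on every object from the left and from the right, by $r*\id$ and $\id*r$.

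\begin{definition}\label{def:hecke}
A \emph{Hecke category of type $\Dd$} is an idempotent complete stable monoidal category $\Hh$ with an identification of rings $\Map(\one,\one)=R$ and the following data.
\begin{itemize}
\item[(H1)] Objects $\Delta_w$, $w\in W$, generating $\Hh$ as a thick subcategory. We require $\Delta_e=\one$, $\Map(\Delta_w,\one)=0$ for $w\neq e$, and $\Delta_x\Delta_y\cong\Delta_{xy}$ whenever $\ell(xy)=\ell(x)+\ell(y)$.
\item[(H2)] For each $s\in S$, a two-sided inverse $\nabla_s$ of $\Delta_s$ and cofiber sequences
\[
\Delta_s\to\Theta_s\xrightarrow{p}\one,\qquad\one\xrightarrow{i}\Theta_s\to\nabla_s
\]
with $pi=1-e^{\alpha_s}$. We require $\id_{\Delta_s}*r=s(r)*\id_{\Delta_s}$ for $r\in R$.
\item[(H3)] A stable right $\Hh$-module $\Mm$, generated as a thick subcategory by an object $m$. We require that $r\mapsto\id_m*r$ is an isomorphism $R\simeq\Map(m,m)$ and that $m\Delta_s\cong m$ for all $s$.
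\end{itemize}
\end{definition}

Fix such a category. Put $\nabla_w=(\Delta_{w^{-1}})^{-1}$. A \emph{$\Delta$-flag} of an object is a presentation as an iterated extension of unshifted objects $\Delta_w$, and similarly for $\nabla$. Let $\Tt\subset\Hh$ consist of the summands of finite sums of products of the $\Theta_s$. Using only $s\in I$, we obtain $\Tt_I\subset\Tt$. Let $\Hh_I$ be the thick subcategory generated by $\Tt_I$.

The octahedral axiom and (H2) give a cofiber sequence
\begin{equation}\label{eq:cone}
\Delta_s\to\nabla_s\to\operatorname{cone}(1-e^{\alpha_s}\colon\one\to\one).
\end{equation}

\subsection{Formality}

\begin{lemma}\label{lem:orth}
As a left $R$-module, $\Map(\Delta_x,\nabla_y)$ is $R$ if $x=y$, and zero otherwise.
\end{lemma}
\begin{proof}
We use induction on $\ell(y)$, starting from (H1). Let $ys<y$. It suffices to identify
\[
\Map(\Delta_x,\nabla_y)=\Map(\Delta_x\Delta_s,\nabla_{ys})
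\]
with $\Map(\Delta_{xs},\nabla_{ys})$. This is clear if $xs>x$. If $xs<x$, then $x\neq ys$, so $\Map(\Delta_x,\nabla_{ys})=0$. By \eqref{eq:cone}, the cone of $\Delta_x\Delta_s\to\Delta_x\nabla_s\cong\Delta_{xs}$ is the cone of an endomorphism of $\Delta_x$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:flags}
Every product of objects $\Theta_s$ has a $\Delta$-flag and a $\nabla$-flag. The inclusion of $\Tt$ extends to a monoidal equivalence $\Ch^b(\Tt)\simeq\Hh$.
\end{lemma}
\begin{proof}
The object $\Delta_w\Theta_s$ has a flag with terms $\Delta_w$ and $\Delta_{ws}$. For $ws>w$ this comes from the first sequence in (H2), and for $ws<w$ from the second. Exchanging the two sequences, we see that $\nabla_w\Theta_s$ has a flag with terms $\nabla_w$ and $\nabla_{ws}$. This proves the first claim.

By Lemma~\ref{lem:orth}, mapping spectra in $\Tt$ are therefore concentrated in degree zero. The thick subcategory generated by $\Tt$ is monoidal and contains every $\Delta_s$, so it is $\Hh$. Now apply Proposition~\ref{prop:complexes}.
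\end{proof}

\subsection{The Soergel functor}
Call a product of objects $\Delta_s$ and $\nabla_s$ a \emph{braid object}. Let $\Ff$ be the full subcategory of the homotopy category of $\Hh$ formed by the summands of iterated extensions of braid objects. It is monoidal and contains $\Tt$. For $M\in\Ff$ put
\[
\V(M)=\Hom_\Mm(m,mM).
\]
The two actions of $R$ on $M$ make $\V(M)$ a bimodule.

\begin{proposition}\label{prop:V}
The functor $\V$ lifts to a monoidal functor $\Ff\to\Aa$, with structure maps
\begin{equation}\label{eq:lax}
\V(M)\otimes_R\V(N)\to\V(MN),\qquad f\otimes g\mapsto(f*\id_N)\circ g.
\end{equation}
It sends cofiber sequences with terms in $\Ff$ to short exact sequences, and $\V(\Delta_w)\cong\V(\nabla_w)\cong R_w$.
\end{proposition}
\begin{proof}
Braid objects fix $m$ up to isomorphism, and $\Hom(m,m[1])=0$. So $mM$ is a summand of some $m^{\oplus k}$ for $M\in\Ff$. The right action on $\V(M)$ is precomposition with $\Hom(m,m)=R$. Hence $\V(M)$ is finitely generated projective on the right, and $\V$ is exact.

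The maps \eqref{eq:lax} are associative and unital. The map
\[
\Hom(m,m')\otimes_R\V(N)\to\Hom(m,m'N)
\]
is bijective for $m'=m$, hence for $m'=mM$. So $\V$ is monoidal as a functor to bimodules. By (H2) and (H3) we have $\V(\Delta_s)\cong R_s$. Monoidality then determines the bimodules $\V(\Delta_w)$ and $\V(\nabla_w)$.

It remains to construct the decomposition. The objects of $\Hh$ annihilated on the right by a nonzero element of $R$ form a thick subcategory $\mathcal N$. It is a left ideal. If $r$ annihilates $N$, then $w^{-1}(r)$ annihilates $N\Delta_w$, so $\mathcal N$ is also a right ideal. Thus $\Hh_Q=\Hh/\mathcal N$ is monoidal. It is the central localization of $\Hh$ at $R\smallsetminus\{0\}$, with morphism groups $\Hom(M,N)\otimes_RQ$.

In $\Hh_Q$ we have $\Delta_s\cong\nabla_s$ by \eqref{eq:cone}. Consequently $\Delta_w\cong\nabla_w$ and $\Delta_x\Delta_y\cong\Delta_{xy}$ there, for all $w,x,y$. By Lemma~\ref{lem:orth}, the $\Delta_w$ are pairwise orthogonal in $\Hh_Q$, with endomorphisms $Q$ in degree zero. So each $M\in\Ff$ becomes a finite direct sum of objects $\Delta_w$, and every morphism preserves the isotypic components.

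Since $\V$ is right $R$-linear, $\V(-)\otimes_RQ$ is defined on morphisms of $\Hh_Q$ between objects of $\Ff$. We let $\V(M)^w$ be the image of the projector onto the $\Delta_w$-isotypic component. This is functorial. It is compatible with \eqref{eq:lax} because $\Delta_x\Delta_y\cong\Delta_{xy}$ in $\Hh_Q$.
\end{proof}

\begin{theorem}\label{thm:recognition}
The functor $\V$ is a monoidal equivalence $\Tt\simeq\SBim_\Dd$ with $\V(\Theta_s)\cong B_s$. Hence $\Hh\simeq\Ch^b(\SBim_\Dd)$ as monoidal categories.
\end{theorem}
\begin{proof}
Applying $\V$ to (H2) and using Lemma~\ref{lem:Bs}, we get $\V(\Theta_s)\cong B_s$. In view of Lemma~\ref{lem:flags} and the idempotent completeness of $\Tt$, it remains to show that $\V$ is fully faithful on $\Tt$. For this we follow the reduction to the unit object used in \cite{EE1}.

We claim that
\[
\Hom(\one,N)\to\Hom_\Aa(R_e,\V N)=\V(N)\cap\V(N)^e
\]
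is bijective if $N$ has a $\nabla$-flag. For $N=\one$ it is the identity of $R$. For $N=\nabla_w$ with $w\neq e$ both sides vanish. On cofiber sequences of objects with $\nabla$-flags, the source is exact by Lemma~\ref{lem:orth} and the target is left exact. The claim follows by the five lemma.

An extension of dualizable objects is dualizable. So $\Theta_s$ has a dual $\Theta_s^\vee$ with $\Hom(M\Theta_s,N)=\Hom(M,N\Theta_s^\vee)$. Dualizing (H2) gives cofiber sequences
\[
\one\to\Theta_s^\vee\to\nabla_s,\qquad\Delta_s\to\Theta_s^\vee\to\one.
\]
Thus $\Theta_s^\vee\in\Ff$, and right multiplication by $\Theta_s^\vee$ preserves objects with $\nabla$-flags, as in Lemma~\ref{lem:flags}. Now let $M,N$ be products of objects $\Theta_s$. Monoidal functors preserve duals. So the map $\Hom(M,N)\to\Hom_\Aa(\V M,\V N)$ is identified with the map of the claim for $NM^\vee$, which is bijective.
\end{proof}

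\subsection{Parabolic extensions}
Let $\bD=\bigoplus_{I,J}\bD_{I,J}$ be an idempotent complete stable monoidal category whose summands multiply like matrix entries. Its unit is a sum of objects $\one_I\in\bD_{I,I}$. Suppose that $\Hh$ is a thick monoidal subcategory of $\bD_{\emptyset,\emptyset}$.

\begin{definition}\label{def:parabolic}
We call $\bD$ a \emph{parabolic extension} of $\Hh$ if, for each $I\neq\emptyset$, we are given $a_I\in\bD_{\emptyset,I}$, $b_I\in\bD_{I,\emptyset}$ and $\varepsilon_I\colon a_Ib_I\to\one$ such that the following hold.
\begin{itemize}
\item[(P1)] For all $J$, $E\in\bD_{I,J}$ and $F\in\bD_{\emptyset,J}$, the map $\varepsilon_I$ induces an isomorphism $\Map(E,b_IF)\simeq\Map(a_IE,F)$.
\item[(P2)] There is an exact fully faithful functor of right $\Hh_I$-modules $\Mm\to\bD_{I,\emptyset}$ sending $m$ to $b_I$.
\item[(P3)] The object $C_I=a_Ib_I$ is an iterated extension of objects $\Delta_w$ with $w\in W_I$.
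\end{itemize}
We put $a_\emptyset=b_\emptyset=\one$. Let $\Hh_{I,J}\subset\bD_{I,J}$ be the thick subcategory generated by the objects $b_IMa_J$ with $M\in\Hh$.
\end{definition}

By (P3), the category $\bigoplus\Hh_{I,J}$ is closed under the product of $\bD$. It need not contain the unit of $\bD$, so we regard it for now as a non-unital monoidal category.

Under (P1), the identity of $a_I$ corresponds to a map $\eta_I\colon\one_I\to b_Ia_I$. One triangle identity for $(\eta_I,\varepsilon_I)$ holds by definition, and the other follows from the injectivity in (P1). Hence $C_I$ is a coalgebra in the homotopy category, with counit $\varepsilon_I$ and comultiplication $\delta_I=\id_{a_I}*\eta_I*\id_{b_I}$.

\begin{lemma}\label{lem:coalgebra}
The object $C_I$ lies in $\Tt_I$ and corepresents $\V|_{\Tt_I}$. Under this identification, $\varepsilon_I$ corresponds to $1\in\V(\one)$, and \eqref{eq:lax} becomes $f\otimes g\mapsto(f*g)\circ\delta_I$.
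\end{lemma}
\begin{proof}
We first use an argument of Taylor \cite[\S3]{Tay}. By (P2) and (H3) we have $b_I\nabla_{w_I}\cong b_I$, and so $C_I\nabla_{w_I}\cong C_I$. For $w\in W_I$ we have $\Delta_w\nabla_{w_I}\cong\nabla_{ww_I}$. Therefore the flag in (P3) also yields a $\nabla$-flag of $C_I$. Lemma~\ref{lem:orth} and Proposition~\ref{prop:complexes}(2), applied to $\Tt_I\subset\Hh_I$, show that $C_I\in\Tt_I$.

Drop the index $I$ from $a,b,C,\eta,\delta$. For $M\in\Tt_I$, conditions (P1) and (P2) give
\[
\Hom(C,M)\cong\Hom(b,bM)\cong\V(M),\qquad f\mapsto\tilde f=(\id_b*f)\circ(\eta*\id_b).
\]
The second bijection respects the products \eqref{eq:lax}, since it comes from a module functor. The counit corresponds to $\id_b$. Finally, for $f\colon C\to M$ and $g\colon C\to N$, both $(\tilde f*\id_N)\circ\tilde g$ and the image of $(f*g)\circ\delta$ equal
\[
b\xrightarrow{\ \eta*\eta*\id\ }babab=bCC\xrightarrow{\ \id*f*g\ }bMN.\qedhere
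\]
\end{proof}

\begin{theorem}\label{thm:parabolic}
Let $\Hh$ and $\Hh'$ be Hecke categories of type $\Dd$ with parabolic extensions. The monoidal equivalence $\Phi\colon\Hh\simeq\Hh'$ given by Theorem~\ref{thm:recognition} satisfies $\Phi(\Delta_w)\cong\Delta_w'$. It extends to an equivalence of non-unital monoidal categories
\[
\bigoplus_{I,J}\Hh_{I,J}\simeq\bigoplus_{I,J}\Hh'_{I,J}
\]
which preserves the summands and sends $b_IMa_J$ to $b'_I\Phi(M)a'_J$.
\end{theorem}
\begin{proof}
The object $\Delta_s$ is the fiber of any generator of the free rank one module $\Hom(\Theta_s,\one)$. So $\Phi$ preserves the $\Delta_s$, and hence all $\Delta_w$.

By construction, $\Phi$ restricts to $\Tt_I\simeq\Tt'_I$ and there is a monoidal isomorphism $\V'\Phi\cong\V$ on $\Tt$. Lemma~\ref{lem:coalgebra} and the Yoneda lemma give isomorphisms of coalgebras $\Phi(C_I)\cong C'_I$. It thus suffices to reconstruct $\bigoplus\Hh_{I,J}$ from the ordinary monoidal category $\Tt$ and its coalgebras $C_I$.

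Define a category $\mathcal K$ whose objects are triples $(I,M,J)$ with $M\in\Tt$. Triples with different outer entries have only zero morphisms between them. A morphism $(I,M,J)\to(I,N,J)$ is a map $f\colon C_IMC_J\to N$. Its composite with a further morphism $g$ is
\[
g\circ(\id*f*\id)\circ(\delta_I*\id_M*\delta_J).
\]
The product of objects is $(I,M,J)(J,M',J')=(I,MC_JM',J')$, and is zero if the inner indices differ. The product of morphisms $f$ and $f'$ is
\[
C_IMC_JM'C_{J'}\longrightarrow(C_IMC_J)\,C_J\,(C_JM'C_{J'})\xrightarrow{\ f*\id*f'\ }NC_JN',
\]
where the first map comultiplies $C_J$ twice. The associators come from $\Tt$.

Consider the assignment
\[
(I,M,J)\mapsto b_IMa_J,\qquad f\mapsto(\id_{b_I}*f*\id_{a_J})\circ(\eta_I*\id_{b_IMa_J}*\eta_J).
\]
It preserves identities by the triangle identities. It preserves composites and products because $\delta$ inserts a copy of $\eta$, and such insertions commute with each other. The triangle identities also show that it induces bijections
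\begin{equation}\label{eq:homs}
\Hom(C_IMC_J,N[k])\cong\Hom(b_IMa_J,b_INa_J[k])\qquad(k\in\Z).
\end{equation}

Let $\Tt_{I,J}$ consist of the summands of the objects $b_IMa_J$ with $M\in\Tt$. Since $C_IMC_J\in\Tt$, the groups \eqref{eq:homs} vanish for $k\neq0$. So $\bigoplus\Tt_{I,J}$ is an ordinary category, and we have identified it monoidally with the additive and idempotent completion of $\mathcal K$. It generates $\bigoplus\Hh_{I,J}$ as a thick subcategory. Proposition~\ref{prop:complexes} therefore gives a non-unital monoidal equivalence $\Ch^b(\bigoplus\Tt_{I,J})\simeq\bigoplus\Hh_{I,J}$, which completes the reconstruction.
\end{proof}

\section{Soergel description of $K$-motives}\label{sec:K}

\subsection{Reduced $K$-motives}
We write $\DK$ for the reduced $K$-motives of \cite[\S3]{EE1} and \cite[\S2]{EE2}, which are based on \cite{Ho}, and $\cst$ for the constant object. Besides base change, localization and the projection formula, we use the following properties.
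\begin{enumerate}
\item If $f$ is smooth, then $f^!\simeq f^*$. If $f$ is an affine bundle, or a tower of such, then $f^*$ is fully faithful. For an affine bundle, $f_!\cst\cong f_*\cst\cong\cst$.
\item If $i$ is a closed immersion of smooth stacks, then $i^!\cst\cong\cst$, and $i^!\cst\to i^*\cst$ is the $K$-theoretic Euler class of the normal bundle.
\item On $\pt/B$ and on $\pt/T$ we have $\Map(\cst,\cst)=R$.
\item If $f$ is a smooth proper map of smooth stacks, the composite $\cst\to f_*\cst\cong f_!f^!\cst\to\cst$ is the class of $Rf_*\mathcal O$. This is a case of the description of composition as convolution in $G$-theory \cite{Eb2}.
\end{enumerate}
Put $\bD^K_{I,J}=\DK(P_I\bs G/P_J)$. Convolution is $*$-pullback to $P_I\bs G\times^{P_J}G/P_{J'}$, followed by tensor product and $!$-pushforward along multiplication. These constructions need no hypothesis on $\Dd$.

Let $i_w\colon B\bs BwB/B\to B\bs G/B$ be the inclusion and $\Delta_w=i_{w,!}\cst$. Let $\Hh^K_\Dd$ be the thick subcategory generated by the $\Delta_w$. Every perfect complex of $R$-modules is a finite complex of free modules, because $K_0(R)=\Z$. So the $\Delta_w$ generate $\Hh^K_\Dd$ even as a stable subcategory, and our definition agrees with that of \cite{EE1}.

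\subsection{The Borel case}

\begin{proposition}\label{prop:KH}
The category $\Hh^K_\Dd$ is a Hecke category of type $\Dd$. One can take for $\Theta_s$ the constant object $E_s$ on $B\bs P_s/B$.
\end{proposition}
\begin{proof}
(H1) We have $\Map(\one,\one)=R$ by (3), and $i_e^*\Delta_w=0$ for $w\neq e$. If lengths add, multiplication $BxB\times^BByB\to BxyB$ is an isomorphism, so $\Delta_x\Delta_y\cong\Delta_{xy}$.

(H2) Put $\nabla_s=i_{s,*}\cst$. The two cofiber sequences are the localization sequences of $E_s$. The normal line to the base point of $P_s/B\cong\mathbb P^1$ has weight $-\alpha_s$. By (2), we get $pi=1-e^{\alpha_s}$ after rescaling $i$ by a unit. The two actions of $R$ on $\Delta_s$ come from the two maps $B\bs BsB/B\to\pt/B$. On $\pt/T$ these differ by $s$, as required.

We compute $\Delta_s\nabla_s$. By (1), it suffices to pull back along the points $\pt/T\to B\bs P_s/B$ given by $w\in\{e,s\}$. The fiber of multiplication over such a point is $T\bs\mathbb P^1$, and its two projections to $B\bs P_s/B$ are pro-smooth. Let $j_e,j_s$ be the inclusions of the complements of the fixed points $e,s\in\mathbb P^1$, and let $f\colon T\bs\mathbb P^1\to\pt/T$. By base change, the pullback is
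\[
f_*(j_{e,!}\cst\otimes j_{w,*}\cst).
\]
For $w=e$ this is $f_!j_{e,!}\cst\cong\cst$. For $w=s$ it is the fiber of the map $f_*j_{s,*}\cst\to\cst$ given by restriction to $e$. That map is an isomorphism by (1). Thus $\Delta_s\nabla_s\cong\one$. Exchanging $!$ and $*$ gives $\nabla_s\Delta_s\cong\one$.

By \eqref{eq:cone}, $\Delta_w\Delta_s$ lies in the thick subcategory generated by $\Delta_w$ and $\Delta_{ws}$. So $\Hh^K_\Dd$ is indeed closed under convolution.

(H3) Let $q_1,q_2\colon B\bs G/B\to\pt/B$ be the two projections. They make $B\bs G/B$ a groupoid over $\pt/B$. So $\Hh^K_\Dd$ acts on $\DK(\pt/B)$ by $NM=q_{2,!}(q_1^*N\otimes M)$. Take $m=\cst$. Then $\Map(m,m)=R$. Moreover $m\Delta_s\cong m$, since $q_2i_s$ is an affine bundle. The thick subcategory $\Mm$ generated by $m$ is therefore a submodule.
\end{proof}

\subsection{The parabolic case}
Let $a_I$ and $b_I$ be the constant objects on the closed substacks $B\bs P_I/P_I$ and $P_I\bs P_I/B$.

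\begin{proposition}\label{prop:KP}
These objects make $\bD^K$ a parabolic extension of $\Hh^K_\Dd$. The resulting category $\Hh^K_{I,J}$ consists of the objects whose pullback to $B\bs G/B$ lies in $\Hh^K_\Dd$. Moreover, $\one_I\in\Hh^K_{I,I}$.
\end{proposition}
\begin{proof}
The product $C_I=a_Ib_I$ is the constant object on $B\bs P_I/B$, which gives (P3). Let $\varepsilon_I$ be the restriction to the closed stratum. Left convolution with $a_I$ and $b_I$ is pullback and pushforward along the proper map $B\bs G/P_J\to P_I\bs G/P_J$. By proper base change, the counit of this adjunction is convolution with $\varepsilon_I$. This is (P1).

Since $P_I\bs P_I/B=\pt/B$, pushforward embeds $\DK(\pt/B)$ fully faithfully in $\bD^K_{I,\emptyset}$. It intertwines the actions of $\Hh_I$, both of which are defined by the groupoid $B\bs P_I/B$. This is (P2).

The object $b_Ia_I$ is $f_*\cst$ for $f\colon\pt/B\to\pt/P_I$. As $R\Gamma(P_I/B,\mathcal O)$ is the trivial representation, property (4) shows that $\one_I$ is a summand of $b_Ia_I$. The pullback of $F\in\bD^K_{I,J}$ to $B\bs G/B$ is $a_IFb_J$. If it lies in $\Hh^K_\Dd$, then $F\in\Hh^K_{I,J}$, being a summand of $b_I(a_IFb_J)a_J$. Conversely, the pullback of $b_IMa_J$ is $C_IMC_J$, which lies in $\Hh^K_\Dd$ whenever $M$ does.
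\end{proof}

\begin{remark}
The category of \cite{EE2} is the thick subcategory generated by the $!$-extensions of constant objects from double cosets. By the proposition it is contained in $\Hh^K_{I,J}$. Equality holds if $L_I$ has simply-connected derived group. Indeed, $B\bs BwB/B\to P_I\bs P_IwP_J/P_J$ is a tower of affine bundles followed by a base change of $f\colon\pt/B_L\to\pt/L$, where $L$ is a Levi subgroup of $L_I$ with Borel subgroup $B_L$. By \cite[\S2.2]{EE2}, $f_!\cst$ is a finite sum of copies of $\cst$ when $L$ has simply-connected derived group.
\end{remark}

\section{Whittaker sheaves with arbitrary monodromy}\label{sec:whit}

A sheaf will mean an object of the derived category of sheaves of abelian groups in the analytic topology, with the six functors as in \cite[\S5.1]{EE1}. For a contractible Lie group, equivariant sheaves form a full subcategory. Its inclusion has left adjoint $\act_!\pr^!$ and right adjoint $\act_*\pr^*$, where $\act$ and $\pr$ are the action and projection maps. A sheaf on a $\hT$-space is \emph{monodromic} if it is equivariant for the universal cover $\exp\colon\widehat{\mathfrak t}\to\hT$, see \cite[\S5.2]{EE1}.

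\subsection{The monodromic Hecke category}
Let $n=\dim\hT$ and let $\Ll=\exp_!\Z$ be the free local system on $\hT$. Denote by $i_w\colon Y_w\to Y$ the inclusion and by $\Ll_w$ the pullback of $\Ll$ to $Y_w\cong\C^{\ell(w)}\times\hT$. Put
\[
\Delta_w=i_{w,!}\Ll_w[2n+\ell(w)].
\]
The category $\Hh^{\mon}_{\hD}$ is the thick subcategory of $\hU$-equivariant sheaves on $Y$ generated by these objects. Convolution is $FM=\mu_!(F\mathbin{\widetilde\boxtimes}M)$, where $\mu\colon\hG\times^{\hU}Y\to Y$ is the action map. The object $\one=\Delta_e$ is a unit for monodromic sheaves. The shift $[n]$ identifies the category and product of \cite[\S6]{EE1} with ours.

\subsection{The additional variable}
For a sheaf $F$ on a space with an $\R$-action, let $\Pi F$ be its $!$-convolution with $\Z_{[0,\infty)}$. The map $\Z_{[0,\infty)}\to\Z_{\{0\}}$ becomes an isomorphism after convolution with $\Z_{[0,\infty)}$. So $\Pi$ is right adjoint to the inclusion of the sheaves with $\Pi F\simeq F$, which we call \emph{enhanced}. The compactly supported cohomology of a closed half-line vanishes. Thus
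\begin{equation}\label{eq:kill}
\Pi F=0\quad\text{if $F$ is locally constant along every $\R$-orbit.}
\end{equation}
For a continuous function $f\colon Z\to\R$ and a sheaf $F$ on $Z$, let $F^f$ be the pullback of $F$ to $\{(z,r)\mid r\geq f(z)\}$, extended by zero to $Z\times\R$. It is enhanced. The functor $F\mapsto F^f$ is fully faithful, since this subset is closed and homeomorphic to $Z\times[0,\infty)$.

\subsection{Whittaker categories}
Consider the group $\widetilde G=\hG\times\R$ and its subgroups
\[
V_I=\{(vu,\re\chi(u))\mid v\in\hU^I,\ u\in\hU_I^-\}.
\]
The image of $V_I$ in $\hG$ is the conjugate of $\hU$ by $w_I$. So $\widetilde G/V_J$ is an $\R$-torsor over a copy of $Y$, and $\widetilde G/V_\emptyset=Y\times\R$. A subset of $\widetilde G/V_J$ is \emph{bounded} if it lies over some $Y_{\le d}$. On invariant bounded subsets, $V_I$ acts through contractible Lie groups.

\begin{definition}
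Let $\bD^{\mon}_{I,J}$ be the category of enhanced $V_I$-equivariant sheaves on $\widetilde G/V_J$ with bounded support. If $I=\emptyset$ we require them to be monodromic on the left, and if $J=\emptyset$ on the right.
\end{definition}

Convolution along $\widetilde G\times^{V_J}\widetilde G/V_{J'}\to\widetilde G/V_{J'}$ makes $\bD^{\mon}=\bigoplus\bD^{\mon}_{I,J}$ monoidal. For $I\neq\emptyset$, the unit $\one_I$ is obtained by applying $\Pi$ to the skyscraper at the base point. The functor $M\mapsto M^0=M\boxtimes\Z_{[0,\infty)}$ is a fully faithful monoidal functor $\Hh^{\mon}_{\hD}\to\bD^{\mon}_{\emptyset,\emptyset}$, which we treat as an inclusion.

\subsection{Averaging}
Fix $I\neq\emptyset$. Let $\hU_I^-$ act on $\widetilde G/V_J$ through $V_I$, and put
\[
\Av^\chi_!=\act_!\pr^*,\qquad\Av^\chi_*=\act_*\pr^*.
\]
Let $\Av^{\mon}$ be the functor $\act_!\pr^!$ for the left action of $\widehat{\mathfrak t}\ltimes\hU_I$. Since $\hU^I$ is normal in $\hP_I$, we obtain functors
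\[
\Av^\chi_!\colon\bD^{\mon}_{\emptyset,J}\to\bD^{\mon}_{I,J},\qquad\Av^{\mon}\colon\bD^{\mon}_{I,J}\to\bD^{\mon}_{\emptyset,J}.
\]
By base change they commute with right convolution. So they are given by left convolution with
\[
b_I=\Av^\chi_!(\one)\qquad\text{and}\qquad a_I=\Av^{\mon}(\one_I).
\]
Restriction to $1\in\hU_I^-$ gives a map $\Av^\chi_!F\to F$. For $F\in\bD^{\mon}_{\emptyset,J}$ it induces
\[
\Av^{\mon}\Av^\chi_!F\to\Av^{\mon}F\simeq F.
\]
This map also commutes with right convolution. It is therefore of the form $\varepsilon_I*\id_F$ for a morphism $\varepsilon_I\colon a_Ib_I\to\one$.

The next statement adapts the cleanness theorem of Bezrukavnikov--Braverman--Mirkovi\'c \cite{BBM}. Our sheaves are not $\hT$-equivariant, so we use a compact form of the Levi factor in place of its flag variety.

\begin{proposition}\label{prop:clean}
For $F\in\bD^{\mon}_{\emptyset,J}$, the functor $\Pi$ annihilates the cone of $\Av^\chi_!F\to\Av^\chi_*F$.
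\end{proposition}
\begin{proof}
Choose a closed bounded subset $Z\subset\widetilde G/V_J$ which contains the support of $F$ and is stable under $\hP_I\times\R$. We write the action of $\R$ additively. Let $A=X\otimes\R_{>0}\subset\hT$ and $N=A\hU_I$. The sheaf $F$ is $N$-equivariant, because $A$ lifts to a subgroup of $\widehat{\mathfrak t}$. The action map factors as
\[
\hU_I^-\times Z\xrightarrow{\ j\ }\hL_I\times^NZ\xrightarrow{\ \bar\mu\ }Z,\qquad j(u,z)=[u,z+\re\chi(u)],\quad\bar\mu[g,z]=gz.
\]
The map $j$ is a locally closed embedding. The map $\bar\mu$ is proper, since $\hL_I/N$ is compact by the Iwasawa decomposition. So the cone in question is $\bar\mu_!E$, where $E$ is the cone of $j_!\pr^*F\to j_*\pr^*F$. As $\bar\mu_!$ commutes with $\Pi$, it suffices by \eqref{eq:kill} to show that $E$ is locally constant along $\R$-orbits.

Let $E'$ be the pullback of $E$ to $\hL_I\times Z$. By smooth base change, $E'$ is the cone of the map from the $!$-extension to the $*$-extension of a sheaf $F'$ on $\hU_I^-N\times Z$. Here $F'$ is the pullback of $F$ along $(u\nu,z)\mapsto\nu z-\re\chi(u)$. By $N$-equivariance, $F'$ is also the pullback along
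\[
(u\nu,z)\mapsto z-\re\chi(u).
\]
This last map is invariant under the action of $\hU_I^-\times N$ on $\hL_I\times Z$ given by
\[
(u,\nu)\cdot(g,z)=(ug\nu^{-1},z+\re\chi(u)).
\]
Hence $E'$ is equivariant for this action.

By the Bruhat decomposition, it remains to consider $E'$ on $\{g\}\times Z$, where $g$ normalizes $\hT$. Let $w\in W_I$ be the class of $g$. If $w=e$, then $E'$ vanishes there, because $\hU_I^-N$ is closed in the open set $\hU_I^-\hT\hU_I$. Otherwise choose $s\in I$ with $sw<w$. Then $g^{-1}y_s(c)g\in\hU_I$ for all $c\in\R$. The element $(y_s(c),g^{-1}y_s(c)g)$ acts on $\{g\}\times Z$ as translation by $c$. So $E'$ is $\R$-equivariant on $\{g\}\times Z$.
\end{proof}

\begin{corollary}\label{cor:P1}
The data $(a_I,b_I,\varepsilon_I)$ satisfy \textup{(P1)}.
\end{corollary}
\begin{proof}
Let $E\in\bD^{\mon}_{I,J}$ and $F\in\bD^{\mon}_{\emptyset,J}$. The map in (P1) is the composite
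\[
\Map(E,\Av^\chi_!F)\to\Map(E,\Av^\chi_*F)\to\Map(E,F)\simeq\Map(\Av^{\mon}E,F).
\]
The first arrow is invertible by Proposition~\ref{prop:clean}, since $E$ is enhanced. The second is invertible since $E$ is equivariant.
\end{proof}

\section{Soergel description of monodromic and Whittaker sheaves}\label{sec:mon}

\subsection{Rank one calculations}
The sheaf $\Delta_s$ is the convolution of $\one$ with the $!$-extension of $\Z[1]$ from $\hU\dot s\hU/\hU$. So, on right monodromic sheaves, $F\mapsto F\Delta_s$ is integration over a family of affine lines:
\begin{equation}\label{eq:radon}
(F\Delta_s)_{g\hU}=\Gamma_c(\Lambda_g,F)[1],\qquad\Lambda_g=\{gx_s(z)\dot s^{-1}\hU\mid z\in\C\}.
\end{equation}
The same formula applies on $Y\times\R$.

The following calculations are those of Taylor \cite{Tay}, who assumes a connected center and field coefficients. We repeat them to show that neither assumption is needed.

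\begin{lemma}\label{lem:monH12}
The category $\Hh^{\mon}_{\hD}$ is closed under convolution and satisfies \textup{(H1)} and \textup{(H2)}.
\end{lemma}
\begin{proof}
We have $\Map(\one,\one)=\Map(\Ll,\Ll)=R$. Condition (H1) follows as in Proposition~\ref{prop:KH}, and so does closure under convolution once (H2) is known. The two actions of $R$ are left and right monodromy. They differ by $s$ on $\Delta_s$ because $\dot st=s(t)\dot s$.

Put $\nabla_s=i_{s,*}\Ll_s[2n+1]$. The map $(c,t)\mapsto y_s(c)t\hU$ identifies $\C\times\hT$ with a neighborhood of $Y_e$ in $\hP_s/\hU$. By \eqref{eq:sl2}, the restriction of $\Ll_s$ to $\C^\times\times\hT$ is the pullback of $\Ll$ along $(c,t)\mapsto\alpha_s(c)t$. Its monodromy around $c=0$ is $e^{\pm\alpha_s}$. Taking the cohomology of a circle, we find that $i_e^*\nabla_s$ is the cone $D$ of $1-e^{\alpha_s}$ on $\one$. Define
\[
T_s=\nabla_s\times_D\one.
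\]
The projections of $T_s$ to $\one$ and $\nabla_s$ have fibers $\Delta_s$ and $\one$, and the composite $\one\to T_s\to\one$ is $1-e^{\alpha_s}$. So we can take $\Theta_s=T_s$.

Finally we compute $\nabla_s\Delta_s$ by \eqref{eq:radon}. For $t\in\hT$, the line $\Lambda_t$ is $x_s(\C)\dot s^{-1}s(t)\hU$, a fiber of $Y_s\to\hT$. So the restriction of $\nabla_s\Delta_s$ to $Y_e$ is $s^*\Ll[2n]\cong\one$. The line $\Lambda_{\dot st}$ is $y_s(\C)s(t)\hU$. On it, $\nabla_s$ is the $*$-extension of a shifted local system from $\C^\times$ to $\C$. Its compactly supported cohomology is that of a local system on $S^1\times[0,\infty)$, and vanishes. By $\hU$-equivariance we get $\nabla_s\Delta_s\cong\one$. Applying inversion on $\hP_s$ gives $\Delta_s\nabla_s\cong\one$.
\end{proof}

\subsection{The Whittaker module}
By a sheaf on $Y\times\R$ with arbitrary support we mean a system of sheaves on the $Y_{\le d}\times\R$, compatible under $*$-restriction. The category $\Hh^{\mon}_{\hD}$ acts on right monodromic sheaves of this kind. Indeed, for $M\in\Hh^{\mon}_{\hD}$, the restriction of $FM$ to a bounded set depends only on the restriction of $F$ to a bounded set.

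Let $m$ be the extension by zero of
\[
(\tau^*\Ll[2n])^{\re\chi}
\]
from $\Omega\times\R$ to $Y\times\R$. Let $\Mm$ be the thick subcategory it generates.

\begin{proposition}\label{prop:monH3}
The object $m$ satisfies \textup{(H3)}. Hence $\Hh^{\mon}_{\hD}$ is a Hecke category of type $\Dd$.
\end{proposition}
\begin{proof}
The endomorphisms of $m$ over $Y_{\le d}$ are those of $\tau^*\Ll$ on $\Omega\cap Y_{\le d}$. By Section~\ref{sec:bigcell}, they form the ring $R$, acting by right monodromy. Passing to the limit gives $\Map(m,m)=R$.

We compute $m\Delta_s$ by \eqref{eq:radon}. If $\Lambda_g$ meets $\Omega$, then $g\in\hU^-\hP_s$. So we may assume that $g=u\dot st$ or $g=ut$, with $u\in\hU^-$ and $t\in\hT$.

Let $g=u\dot st$. Then $\Lambda_g$ consists of the points $uy_s(c)s(t)\hU$ with $c\in\C$. The stalk of $m\Delta_s$ at $(g\hU,r)$ is the compactly supported cohomology of the closed half-plane $\{\re c\le r-\re\chi(u)\}$ with constant coefficients. This is zero. Thus $m\Delta_s$ is extended by zero from $\Omega\times\R$.

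Let $g=ut$. By \eqref{eq:sl2}, the set $\Lambda_g\cap\Omega$ consists of the points
\[
u\,y_s(c)\,s(t)\alpha_s(c)^{-1}\,\hU,\qquad c=(\alpha_s^\vee(t)z)^{-1}\in\C^\times.
\]
Use $\rho=r-\re\chi(u)$ as the real coordinate on $\Omega\times\R$. Then $m\Delta_s$ is the $!$-pushforward, along the map forgetting $c$, from
\[
\Sigma=\{(ut,\rho,c)\mid c\neq0,\ \re c\le\rho\}
\]
of the pullback of $\Ll[2n+1]$ under $(ut,\rho,c)\mapsto s(t)\alpha_s(c)^{-1}$.

Let $\Sigma_0\subset\Sigma$ be the closed subset where $\re c\le0\le\rho$. The fibers of its complement are the half-planes $\{\re c\le\rho\}$ for $\rho<0$ and the half-open strips $\{0<\re c\le\rho\}$ for $\rho\geq0$. Local systems on these sets have no compactly supported cohomology. So we may replace $\Sigma$ by
\[
\Sigma_0=\Omega\times[0,\infty)\times\{c\neq0,\ \re c\le0\}.
\]
The last factor is homeomorphic to $[0,1]\times\R$. Integrating over it therefore amounts to restricting to $c=-1$ and shifting by $[-1]$. We obtain
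\[
m\Delta_s|_{\Omega\times\R}\cong(\tau^*\sigma^*\Ll[2n])^{\re\chi},\qquad\sigma(t)=s(t)\alpha_s(-1).
\]
The homeomorphism $\sigma$ lifts to the universal cover of $\hT$, so $\sigma^*\Ll\cong\Ll$. Hence $m\Delta_s\cong m$, and $\Mm$ is a submodule.
\end{proof}

\subsection{The Whittaker case}

\begin{proposition}\label{prop:monP}
The objects $a_I$ and $b_I$ make $\bD^{\mon}$ a parabolic extension of $\Hh^{\mon}_{\hD}$.
\end{proposition}
\begin{proof}
Condition (P1) is Corollary~\ref{cor:P1}.

Restriction to the closed subset $\hP_I/\hU\times\R$ commutes with the right action of $\Hh_I$, by base change. We have $\Omega\cap\hP_I/\hU=\hU_I^-\times\hT$, so $m$ restricts to $\Av^\chi_!(\one)=b_I$. As $\hU_I^-$ is contractible, right monodromy gives $\Map(b_I,b_I)=R$. Hence restriction is fully faithful on $\Mm$. This proves (P2).

For (P3), write $\iota=i_{e,*}i_e^*$ for restriction to $Y_e\times\R$. The object $C_I=\Av^{\mon}(b_I)$ is supported over $\hP_I/\hU$. The functor $\Av^{\mon}$ commutes with $\iota$, since $Y_e$ is stable under $\hB$. As $\iota b_I=\one$, we get $\iota C_I\cong\one$.

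The Bruhat stratification filters $C_I$, with graded pieces $i_{x,!}i_x^*C_I$ for $x\in W_I$. A $\hU$-equivariant sheaf on $Y_x\times\R$ is pulled back from $\hT\times\R$. So each piece has the form $N_x\Delta_x$, where $N_x\in\bD^{\mon}_{\emptyset,\emptyset}$ is supported on $Y_e\times\R$. We must show that $N_x\cong\one$.

Let $w\in W_I$. The object $\iota(\Delta_x\Delta_{w^{-1}})$ corresponds to a perfect complex of $R$-modules, whose dual is
\[
\Map(\Delta_x\Delta_{w^{-1}},\one)=\Map(\Delta_x,\nabla_w).
\]
By Lemma~\ref{lem:orth}, this object is $\one$ for $x=w$ and zero otherwise. Left convolution with $N_x$ commutes with $\iota$. Hence $\iota(C_I\Delta_{w^{-1}})\cong N_w$. On the other hand, $C_I\Delta_{w^{-1}}\cong C_I$ by (P2) and (H3). So $N_w\cong\iota C_I\cong\one$.
\end{proof}

Definition~\ref{def:parabolic} now provides the \emph{bi-Whittaker monodromic categories} $\Hh^{\mon}_{I,J}\subset\bD^{\mon}_{I,J}$.

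\section{Universal Koszul duality}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\Dd$ be an arbitrary Kac--Moody root datum.
\begin{enumerate}
\item There are monoidal equivalences
\[
\Hh^K_\Dd\simeq\Ch^b(\SBim_\Dd)\simeq\Hh^{\mon}_{\hD}
\]
under which $E_s$, $B_s$ and $T_s$ correspond. The composite is the identity on $\Map(\one,\one)=R$ and preserves the standard objects $\Delta_w$.
\item The category $\bigoplus_{I,J}\Hh^{\mon}_{I,J}$ has a unit for convolution. The composite in \textup{(1)} extends to a monoidal equivalence
\[
\bigoplus_{I,J}\Hh^K_{I,J}\simeq\bigoplus_{I,J}\Hh^{\mon}_{I,J}
\]
which preserves the summands and the objects $a_I,b_I$. In particular, pushforward and pullback along $B\bs G/P_J\to P_I\bs G/P_J$ correspond to $\Av^\chi_!$ and $\Av^{\mon}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both sides are Hecke categories of type $\Dd$, by Propositions~\ref{prop:KH} and~\ref{prop:monH3}. They have parabolic extensions, by Propositions~\ref{prop:KP} and~\ref{prop:monP}. Theorems~\ref{thm:recognition} and~\ref{thm:parabolic} give (1), as well as a non-unital monoidal equivalence as in (2).

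By Proposition~\ref{prop:KP}, the $K$-theoretic side contains the unit $\bigoplus\one_I$. Its image is then a unit up to homotopy on the monodromic side. A non-unital monoidal $\infty$-category with such an object is monoidal in an essentially unique way, and equivalences respect this structure \cite[\S5.4.3]{Lu}.
\end{proof}

Note that the unit of $\Hh^{\mon}_{I,I}$ is a summand of $b_Ia_I$. It takes the place of the skyscraper, as the free local system does for $I=\emptyset$.

Let $w$ be the shortest element of $W_Iw$. The \emph{parabolic standard object} attached to $w$ is the $!$-extension of $\cst$ from $P_I\bs P_IwB/B$. Dually, the action map embeds $\hU_I^-\times Y_w$ as an open subset of $\hP_Iw\hB/\hU$. The \emph{Whittaker standard object} is the $!$-extension of $(\Z\boxtimes\Ll_w[2n+\ell(w)])^{\re\chi}$, where $\chi$ is evaluated on the factor $\hU_I^-$.

\begin{corollary}\label{cor:onesided}
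The parabolic and Whittaker standard objects generate $\Hh^K_{I,\emptyset}$ and $\Hh^{\mon}_{I,\emptyset}$ as thick subcategories. They correspond under an equivalence $\Hh^K_{I,\emptyset}\simeq\Hh^{\mon}_{I,\emptyset}$ of right modules over $\Hh^K_\Dd\simeq\Hh^{\mon}_{\hD}$.
\end{corollary}
\begin{proof}
On both sides the standard object is $b_I\Delta_w$. For $K$-motives, this holds because $B\bs BwB/B\to P_I\bs P_IwB/B$ is an isomorphism. For sheaves, it is the definition of $\Av^\chi_!$. If $x\in W_I$, then $b_I\Delta_{xw}\cong b_I\Delta_x\Delta_w\cong b_I\Delta_w$. So these objects generate, and Theorem~\ref{thm:main} applies.
\end{proof}

Finally, let $H$ be a simply-connected almost simple complex group with highest root $\theta$. Let $\hD$ be its root datum, enlarged by the simple root $-\theta$ with coroot $-\theta^\vee$. Then $\hG=H(\C(\!(t)\!))$, see \cite[\S2.4]{EE1}, and the dual datum $\Dd$ is not free. Let $\mathsf H$ be the Langlands dual group of $H$ over $\Z$. Let $\mathsf{St}=\widetilde{\mathsf H}\times_{\mathsf H}\widetilde{\mathsf H}$, where $\widetilde{\mathsf H}\to\mathsf H$ is the Grothendieck--Springer map.

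\begin{corollary}\label{cor:loop}
For this datum, $\Hh^K_\Dd$ is monoidally equivalent to the category $\operatorname{Coh}_{\mathsf H}(\mathsf{St})$ of bounded equivariant coherent complexes under convolution.
\end{corollary}
\begin{proof}
By \cite[Theorem 1.1]{DT2}, the category of all monodromic sheaves of abelian groups on $\hU\bs\hG/\hU$ is monoidally equivalent to the ind-completion of $\operatorname{Coh}_{\mathsf H}(\mathsf{St})$. The $\Delta_w$ are compact generators of the former, so its compact objects form $\Hh^{\mon}_{\hD}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Bounded complexes}

We record a standard consequence of the theory of weight structures, compare \cite[Appendix A]{EE1}, in a form that allows non-unital products.

\begin{proposition}\label{prop:complexes}
Let $\mathcal C$ be an idempotent complete stable category. Let $\Tt\subset\mathcal C$ be a full additive subcategory which is closed under summands and generates $\mathcal C$ as a thick subcategory. Assume that $\Hom(M,N[k])=0$ for $M,N\in\Tt$ and $k\neq0$.
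\begin{enumerate}
\item The inclusion extends to an equivalence $\Ch^b(\Tt)\simeq\mathcal C$. If $\mathcal C$ is (non-unital) monoidal and $\Tt$ is a (non-unital) monoidal subcategory, the equivalence is (non-unital) monoidal.
\item If $\Hom(C,M[k])=0=\Hom(M,C[k])$ for all $M\in\Tt$ and $k>0$, then $C\in\Tt$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By hypothesis $\Tt$ is an ordinary category. For any stable target, restriction identifies exact functors on $\Ch^b(\Tt)$ with additive functors on $\Tt$, see \cite[\S7.4]{BCKW}. Applying this one variable at a time gives the same statement for functors of several variables. So the inclusion extends, together with its monoidal structure. The extension is fully faithful because it preserves mapping spectra between generators. Its source is idempotent complete \cite{BS}, so its image is thick and equals $\mathcal C$.

(2) Represent $C$ by a complex with top degree $d$. If $d>0$, the inclusion $C^d[-d]\to C$ is null-homotopic. Then $C^{d-1}\to C^d$ is split surjective, and removing a contractible summand lowers $d$. Negative degrees are removed dually.
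\end{proof}

\end{document}
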